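# Online Euclidean Steiner tree has competitive ratio (2+o(1)) log n / log log n

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1992 Alon and Azar proved an $\Omega(\log n/\log\log n)$ lower bound for online Steiner tree in the Euclidean plane, leaving a gap to the $O(\log n)$ upper bound that holds in every metric space. We close this gap and determine the leading constant: the optimal ratio is $(2+o(1))\log n/\log\log n$. This holds uniformly in all dimensions $d\ge2$, for deterministic and randomized algorithms, and also for online Steiner forest. In $\ell_p$, $1<p<\infty$, the constant is $\max\{2,p\}$. A Banach space admits ratio $o(\log n)$ if and only if it is superreflexive.

## 1. Introduction

A *network* in a real normed space $X$ is a finite union $H$ of segments; $|H|$ is its length. In **online Steiner tree**, terminals arrive one at a time, and the algorithm must keep them connected. It may add segments anywhere in $X$ but may never remove any. In **online Steiner forest**, each request is a *demand*: a pair of distinct terminals that must be connected. The tree problem is the case in which all demands share a terminal.

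Let $L$ be the infimum length of a network serving all requests. An algorithm has competitive ratio $r$ if its expected length is at most $rL$ on every fixed request sequence. Write $R_X(n)$ for the optimal ratio on sequences of at most $n$ requests. All our statements about $R_X(n)$ hold in all four settings: tree or forest, deterministic or randomized. Logarithms are binary.

### Previous results

In every metric space, ratio $O(\log n)$ is achievable for trees (Imase and Waxman [9]) and for forests (Berman and Coulston [5]). This is optimal for general metrics [9].

In the Euclidean plane, Alon and Azar [1] proved the lower bound $\Omega(\log n/\log\log n)$. Angelopoulos [3] obtained an upper bound of this order for a restricted class of instances whose optimal trees have a simple structure. To my knowledge, no $o(\log n)$ bound was known for general inputs, even for randomized algorithms for trees in the plane.

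### New results

**Theorem 1.** For every real inner-product space $X$ of dimension at least 2,
$$R_X(n)=\left(2\pm O\!\left(\frac{\log\log\log n}{\log\log n}\right)\right)\frac{\log n}{\log\log n}.$$
The implied constant is absolute. The upper bound is attained by a deterministic algorithm that knows neither $n$ nor $L$.

**Theorem 2.** Let $X$ be a real Banach space of dimension at least 2.

- (a) If $X$ is finite-dimensional, for example the rectilinear plane, then $R_X(n)=(2+o(1))\log n/\log\log n$.
- (b) If $X=\ell_p$ with $1<p<\infty$, then $R_X(n)=(\max\{2,p\}+o(1))\log n/\log\log n$.
- (c) If $X$ is superreflexive, that is, has an equivalent uniformly convex norm, then $R_X(n)=\Theta(\log n/\log\log n)$. Otherwise $R_X(n)=\Theta(\log n)$.

In Theorem 2 the implied constants and rates may depend on $X$. All results are asymptotic; I have not optimized for small $n$.

### Ideas and credit

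The starting point is the analysis of online Euclidean spanners by Bhore, Filtser, Khodabandeh and Tóth [6]; see also [7]. They improve on the usual packing bound by charging the edges built at each scale directly to pieces of an optimal spanner. This works because a nearly shortest path lies in a thin ellipse around its chord.

A Steiner tree has no stretch guarantee, so the ellipse argument does not apply directly. We show that a nearly optimal network nevertheless looks like a single nearly shortest path at most locations and scales. Wherever it does not, it can be shortened at a coarser resolution, and these savings telescope. As a result, edges from about $\frac12\log\log n$ consecutive scales can share one network of length $(1+o(1))L$, on average over the scales.

The principle that a short curve is flat at most scales is that of the analyst's traveling salesman theorem [10, 13], although we do not use that theorem. Our potential is a forest version of the functional in the maximum distance problem (see [2]). A different telescoping argument on a reference forest appears in the recent analysis of greedy Steiner forest [8]. Our lower bound follows the multiscale scheme of [1], with a martingale construction that gives the sharp constant.

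## 2. Preliminaries

For $p\ge2$, call a norm *$p$-convex* if, for some $c\in(0,1]$ and all $u,v$,
$$\Big\|\frac{u+v}2\Big\|^p+c\,\Big\|\frac{u-v}2\Big\|^p\le\frac{\|u\|^p+\|v\|^p}2. \tag{1}$$
Inner-product norms satisfy (1) with $p=2$ and $c=1$. Sections 2–5 prove the following theorem. In those sections, implied constants depend only on $p$ and $c$.

**Theorem 3.** In a space with a $p$-convex norm, there is a deterministic online Steiner forest algorithm that, for all large $n$ simultaneously, has ratio at most
$$\left(p+O\!\left(\frac{\log\log\log n}{\log\log n}\right)\right)\frac{\log n}{\log\log n}.$$

### 2.1 The ellipse lemma

The *excess* of a polygonal path is its length minus the distance between its ends. By the triangle inequality, a subpath has no more excess than the whole path. Put $\kappa=c/p$.

**Lemma 4.** Let $\gamma:[0,\lambda]\to X$ be a unit-speed polygonal path, let $0\le\tau\le\lambda$, and put
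$$D=\big\|\gamma(\tau)-(1-\tau/\lambda)\gamma(0)-(\tau/\lambda)\gamma(\lambda)\big\|.$$
Then $\gamma$ has excess at least $\kappa D^p/\lambda^{p-1}$.

*Proof.* Assume $0<\tau<\lambda$. Let $u=(\gamma(\tau)-\gamma(0))/\tau$, $v=(\gamma(\lambda)-\gamma(\tau))/(\lambda-\tau)$ and $\mu=\min\{\tau,\lambda-\tau\}$. Then $\|u\|,\|v\|\le1$ and
$$D=\frac{\tau(\lambda-\tau)}{\lambda}\|u-v\|\le\mu\|u-v\|.$$
By (1) and the inequality $(1-x)^{1/p}\le1-x/p$, we have $\|u+v\|\le2-2\kappa(D/2\mu)^p$. Hence
$$\|\gamma(\lambda)-\gamma(0)\|\le\mu\|u+v\|+\lambda-2\mu\le\lambda-\kappa D^p/(2\mu)^{p-1}.$$
Finally, $2\mu\le\lambda$. ∎

### 2.2 A base forest

The algorithm maintains a virtual forest $E$ on the terminals, using a variant of the method of [5]. It does not buy the edges of $E$ directly.

For $j\in\mathbb Z$, let $A_j$ be the set of endpoints of the demands so far whose length is at least $2^j$. Maintain a net $N_j\subseteq A_j$: a point entering $A_j$ joins $N_j$ if it is at distance at least $2^j$ from all current points of $N_j$. After each demand, repeat the following step as long as possible.

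> If, for some $j$, two points $u,v\in N_j$ with $\|u-v\|<2^{j+2}$ lie in different components of $E$, add the edge $uv$ to $E$ and give it *level* $j$.

An edge of level $j$ has length in $[2^j,2^{j+2})$, so only finitely many levels need to be examined.

**Lemma 5.**

- (a) $E$ connects every demand.
- (b) There are at most $2L/2^j$ edges of level $j$, and none if $2^j>L$.
- (c) The edges with $2^j\le L/n$ have total length at most $8L$. All edges have total length at most $8(\log n+2)L$.

*Proof.* (a) Fix a time at which the step no longer applies. We show by induction on $j$ that any $x,y\in A_j$ with $\|x-y\|<2^{j+1}$ are connected. For all sufficiently small $j$, the hypothesis forces $x=y$.

For the inductive step, choose $x',y'\in N_j$ at distance less than $2^j$ from $x,y$ respectively. Since $A_j\subseteq A_{j-1}$, induction connects $x$ to $x'$ and $y$ to $y'$. Also $\|x'-y'\|<2^{j+2}$, so $x'$ and $y'$ are connected. Every demand satisfies the hypothesis for some $j$.

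(b) The open balls of radius $2^{j-1}$ around the points of $N_j$ are disjoint. A feasible network has length at least $2^{j-1}$ in each, so $N_j$ has at most $2L/2^j$ points. The level-$j$ edges form a forest on $N_j$. If $2^j>L$, then $A_j$ is empty.

(c) There are fewer than $2n$ edges, which gives the first bound. At most $\log n+1$ other levels occur, and each contributes at most $8L$. ∎

## 3. The algorithm

**Blocks.** A *block* is a pair of integers $(k,b)$ with $k\ge32$. It may receive edges of the levels $bk\le j<(b+1)k$. Its parameters are
$$\rho=2^{bk},\qquad s=\rho/k^2,\qquad h=8s.$$
Note that $2^{-k}\rho\le s\le\rho/1024$. Each block keeps its own set of points called *stations*, initially empty.

For $d\ge0$, let $k(d)$ be the largest integer $k\ge32$ with $(k^42^k)^p\le d$. If there is none, let $k(d)=32$. When an edge $e$ of level $j$ is added to $E$, let $S(e)$ be the current total length of $E$, including $e$. Put
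$$d(e)=\log\big(S(e)/2^j\big),\qquad k=k(d(e)).$$
Assign $e$ to the block $(k,\lfloor j/k\rfloor)$ and route it there as follows.

**Routing $e=uv$.**

1. Divide $e$ into $q=\lfloor |e|/s\rfloor$ equal *links*, with *nodes* $u=x_0,\dots,x_q=v$. Each link has length in $[s,2s)$.
2. For each $i$, if a station created by an earlier edge of this block is at distance at most $h$ from $x_i$, let $\pi(x_i)$ be such a station. Otherwise create a station at $x_i$ and put $\pi(x_i)=x_i$.
3. Go through the sequence $u,\pi(x_0),\dots,\pi(x_q),v$. Buy the segment between each two consecutive points, unless the bought network already connects them.

Afterwards $u$, $v$ and all stations created by $e$ are connected to each other. By Lemma 5(a), the algorithm is feasible.

The *cost of a link* $x_ix_{i+1}$ is the amount paid to join $\pi(x_i)$ to $\pi(x_{i+1})$. It is at most $2s+2h=18s$. The two end segments cost at most $16s$ together. Therefore
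$$\text{routing } e \text{ costs at most } 19|e|. \tag{2}$$

*Remark.* For trees one may insist, as in [1], that each new terminal be joined to the existing network by a single path. To achieve this, simulate the algorithm. When a terminal arrives, follow a simple path in the simulated network towards the first terminal, and buy it only until it first meets the actual network. The result is a tree contained in the simulated network, so our upper bounds still hold.

## 4. The cost of one block

Fix the whole input. From now on, $A_j$, $N_j$ and $E$ have their final values.

A *drawn graph* is a finite multigraph whose vertices have positions in $X$ and whose edges are drawn as segments. Crossings and coincident positions create no connections. Its length is the sum of its edge lengths. We regard interior points of edges as points of the graph, and subdivide freely. Distances refer to positions in $X$, unless they are called *intrinsic*, meaning measured along the graph.

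A drawn graph is *$r$-feasible* if, for every demand, some single component comes within distance $r$ of both its endpoints. Let $\Phi(r)$ be the infimum length of an $r$-feasible drawn graph. Then $\Phi$ is nonincreasing and $0\le\Phi\le L$. Define
$$\Delta_{k,b}=\Phi\big(2^{(b-1)k}\big)-\Phi\big(2^{(b+2)k}\big)\ge0.$$
For each $k$, telescoping gives
$$\sum_{b\in\mathbb Z}\Delta_{k,b}\le3L. \tag{3}$$

**Proposition 6.** The total cost of routing the edges of block $(k,b)$ is at most
$$(1+O(1/k))\,L+O\big(k\,(k^22^k)^p\big)\,\Delta_{k,b}.$$

The rest of this section proves the proposition. Fix the block and a number $\theta>0$. Put $\Delta=\Delta_{k,b}+\theta$ and $R=2^{2k}\rho$.

### 4.1 A comparison forest

Choose an $s$-feasible drawn graph $F$ with $|F|\le\Phi(s)+\theta$. We may assume it is a forest with positive edge lengths. Since $s\ge2^{-k}\rho$,
$$\text{every } R\text{-feasible drawn graph has length at least } |F|-\Delta. \tag{4}$$

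Now retract all leaves of $F$ at unit speed for time $s$. When a leaf edge vanishes, delete it; any vertex that thereby becomes a leaf starts to retract. A component that shrinks to a point is kept as an isolated vertex. Call the resulting forest $G$, and let $\Lambda$ be its number of leaves (vertices of degree one).

Every point of $F$ is within $s$ of what remains of its component, so $G$ is $2s$-feasible. The number of leaves never increases during the retraction, so $|F|-|G|\ge s\Lambda$. With (4), this gives
$$\Lambda\le\Delta/s,\qquad |G|\le |F|\le L+\theta. \tag{5}$$

Call a component *nontrivial* if it is not an isolated vertex. Since $\rho>4s$, an isolated vertex cannot serve a demand of length at least $\rho$. So for each $z\in A_{bk}$ we can fix a point $y(z)$ of a nontrivial component of $G$ with $\|z-y(z)\|\le2s$.

Consider a level $j$ of the block. Put $t=2^j$ and $\ell=22t$, so that $2s+\ell\le R$. Call $z\in N_j$ *regular at level $j$* if the following three conditions hold.

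- **(R1)** The point $y(z)$ has intrinsic distance greater than $\ell$ from every vertex of degree other than two. The closed intrinsic ball of radius $\ell$ around $y(z)$ is then a path of length $2\ell$. We call it the *window* $W(z)$.
- **(R2)** The excess of $W(z)$ is at most $\eta=\kappa s^p/(2\ell)^{p-1}$. Note that $\eta\le s$.
- **(R3)** Every point of a nontrivial component of $G$ within distance $11t$ of $y(z)$ belongs to $W(z)$.

**Lemma 7.** The number of points of $N_j$ that are not regular at level $j$ is $O(\Delta t^{p-1}/s^p)$.

*Proof.* The points $y(z)$, $z\in N_j$, are pairwise at distance at least $t-4s\ge t/2$. So a path of length $O(t)$ contains $O(1)$ of them. In particular, each window meets $O(1)$ other windows. Any family of windows therefore has a pairwise disjoint subfamily containing a constant fraction of its members.

*Failure of (R1).* Cutting the nontrivial components at all vertices of degree other than two gives at most $2\Lambda$ paths. A failing point lies on one of these, within intrinsic distance $\ell$ of an end. So there are $O(\Lambda)=O(\Delta/s)$ failures.

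*Failure of (R2), with (R1) holding.* Take $m$ failing points with disjoint windows, and replace each window by its chord. The resulting graph is $(2s+\ell)$-feasible and has length at most $|G|-m\eta$. By (4), $m\le\Delta/\eta=O(\Delta t^{p-1}/s^p)$.

*Failure of (R3), with (R1) holding.* Take failing points with disjoint windows $W_i$ and centres $y_i$. For each, choose a witness $y_i'\notin W_i$ in a nontrivial component, with $\|y_i-y_i'\|\le11t$.

Draw an arc from $i$ to $i'$ when $y_i'\in W_{i'}$. This digraph has no loops and has outdegree at most one, so it is 3-colourable. Keep the largest colour class, and let $m$ be its size. Now no retained witness lies in a retained window.

Add the $m$ edges $y_iy_i'$ to $G$, obtaining $G^+$. Since $G$ has at most $\Lambda$ nontrivial components, $G^+$ has cycle rank at least $m-\Lambda$.

Regard each of the $2m$ half-windows as a single edge of length $\ell$. Deleting all of them from $G^+$ leaves a forest, because each $y_i$ then has degree one. Extend this forest to a maximal spanning forest $G'$ of $G^+$. The omitted edges are half-windows, and their number is the cycle rank. Thus
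$$|G'|\le|G|+11tm-22t(m-\Lambda).$$
Points of $G'$ that were connected in $G$ remain connected, and each omitted point is within $\ell$ of the centre of its window. So $G'$ is $(2s+\ell)$-feasible. By (4), $11tm\le\Delta+22t\Lambda$, and (5) gives $m=O(\Delta/s)$.

Since $t\ge s$, the three bounds prove the lemma. ∎

### 4.2 Good edges follow the comparison forest

Root every tree of $E$, and call the child endpoint of an edge its *owner*. Distinct edges have distinct owners. An edge of the block is *good* if its owner is regular at the level of the edge, and *bad* otherwise.

Let $M$ be the number of edges in the block, and let $\beta$ be the total length of its bad edges. Summing Lemmas 5(b) and 7 over the levels gives
$$sM\le\frac{4L}{k^2},\qquad \beta\le\sum_{j=bk}^{(b+1)k-1}O\big(\Delta(2^j/s)^p\big)=O\big((k^22^k)^p\Delta\big). \tag{6}$$

Let $e=uv$ be a good edge of level $j$ with owner $u$, and let $t=2^j$. Then $\|y(u)-y(v)\|\le4t+4s\le11t$, so $y(v)\in W(u)$ by (R3). Let $\psi_e:e\to G$ map $e$ at constant speed onto the subpath of $W(u)$ from $y(u)$ to $y(v)$.

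This subpath has length at least $|e|-4s$. It also has length at most $2\ell$ and excess at most $\eta$. By Lemma 4, each of its points is within $s$ of the corresponding point of its chord. That point is in turn within $2s$ of the corresponding point of $e$. Hence
$$\psi_e \text{ is injective with speed at least } 1-4/k^2,\qquad \|\psi_e(x)-x\|\le3s\quad(x\in e). \tag{7}$$

Below, $B(x,r)$ denotes a closed ball.

**Lemma 8.** A ball of radius $\rho$ meets $O(k)$ good edges.

*Proof.* Fix a level $j$ and let $t=2^j$. Suppose two good edges of this level, with owners $u$ and $u'$, meet the ball. Then $\|y(u)-y(u')\|\le8t+2\rho+4s\le11t$, so $y(u')\in W(u)$. This window contains $y(z)$ for only $O(1)$ points $z\in N_j$. So each of the $k$ levels contributes $O(1)$ edges. ∎

Call a point $x$ *clean* if $B(x,4h)$ meets no bad edge and $B(x,22h)$ contains no endpoint of an edge of the block.

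**Lemma 9.** Let $x$ be clean, and let $f,f'$ be edges of the block that meet $B(x,4h)$. Then every point of $f\cap B(x,4h)$ is within $6s$ of $f'$.

*Proof.* Both edges are good. Take $a\in f\cap B(x,4h)$ and $a'\in f'\cap B(x,4h)$. Let $f'$ have owner $u'$ and level $j'$, and put $t'=2^{j'}$. By (7),
$$\|\psi_f(a)-y(u')\|\le3s+8h+4t'+2s\le11t'.$$
So (R3) puts $\psi_f(a)$ in the level-$j'$ window $W(u')$, which also contains $\psi_{f'}(f')$.

The points $\psi_f(a)$ and $\psi_{f'}(a')$ are at distance at most $8h+6s$. The window has excess at most $s$, so their intrinsic distance is less than $9h$.

The point $a'$ is at least $18h$ from both ends of $f'$, and $\psi_{f'}$ has speed at least $1/2$. So $\psi_{f'}(f')$ extends along the window for at least $9h$ on each side of $\psi_{f'}(a')$. It follows that $\psi_f(a)=\psi_{f'}(a'')$ for some $a''\in f'$. By (7), $\|a-a''\|\le6s$. ∎

### 4.3 Charging

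Call a link of $e$ *fresh* if $e$ creates stations at both its ends. A fresh link costs at most its length.

**Lemma 10.** A link $xx^+$ with $x$ clean is either fresh or has cost zero.

*Proof.* Let $e$ be the edge containing the link, and let $e_0$ be the earliest edge of the block that meets $B(x,4h)$. When $e_0$ is routed, this ball contains no station. So every node of $e_0$ in $B(x,3h)$ becomes a station. If $e=e_0$, the link is therefore fresh.

Now consider any node of a later edge that lies in $B(x,2h)$. By Lemma 9, it is within $6s$ of $e_0$, hence within $7s<h$ of a node of $e_0$. That node lies in $B(x,3h)$ and is a station. So later edges create no stations in $B(x,2h)$, and all stations in this ball are created by $e_0$.

If $e\ne e_0$, then $\pi(x)$ and $\pi(x^+)$ are stations in $B(x,h+2s)\subseteq B(x,2h)$. Both were created by $e_0$, so they are already connected. ∎

*Proof of Proposition 6.* By Lemma 10, every payment belongs to one of four classes.

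1. **Bad edges.** These cost at most $19\beta$, by (2).

2. **End segments of good edges.** These cost at most $16sM$.

3. **Fresh links of good edges.** Their images under the maps $\psi_e$ have disjoint interiors. For links of one edge, this follows from injectivity. Suppose fresh links of two different edges had a common image point. By (7), the links would come within $6s$ of each other. Two of their endpoints would then be within $8s=h$. But stations created by different edges are more than $h$ apart. Hence this class costs at most $|G|/(1-4/k^2)$.

4. **Links $xx^+$ of good edges with $x$ not clean.** Let $Z$ consist of all endpoints of edges of the block and all nodes of bad edges. It has at most $2M+2\beta/s$ points, and $x$ lies within $22h\le\rho$ of one of them. By Lemma 8, a ball of radius $22h$ meets $O(k)$ good edges. Each of these has $O(1)$ nodes in the ball. Since a link costs at most $18s$, this class costs $O(ksM+k\beta)$.

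Add the four bounds, apply (5) and (6), and let $\theta\to0$. ∎

## 5. Proof of Theorem 3

Call an edge $e$ of level $j$ *negligible* if $S(e)\le L$ or $2^j\le L/n$. The edges with $S(e)\le L$ have total length at most $L$. By Lemma 5(c) and (2), all negligible edges together cost $O(L)$. So it suffices to bound the cost of the *active* blocks, those that receive a non-negligible edge.

Put $\alpha=\log(8(\log n+2))$ and $D=\log n+\alpha$. By Lemma 5(c), a non-negligible edge of level $j$ satisfies
$$0\le d(e)\le D,\qquad \log L-d(e)\le j\le\log L-d(e)+\alpha.$$

Let $k^*=k(D)=\Theta(\log D)$. For $32\le k\le k^*$, let $\lambda_k$ be the length of the interval $\{d\in[0,D]:k(d)=k\}$. The levels of the non-negligible edges with parameter $k$ lie in an interval of length $\lambda_k+\alpha$. So at most $(\lambda_k+\alpha)/k+2$ blocks with parameter $k$ are active. Proposition 6 and (3) bound the competitive ratio by
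$$O(1)+\sum_{k=32}^{k^*}\big(1+O(1/k)\big)\Big(\frac{\lambda_k+\alpha}{k}+2\Big)+\sum_{k=32}^{k^*}O\big(k^{2p+1}2^{kp}\big). \tag{8}$$

The last sum is within a constant factor of its last term. For large $n$ we have $(k^*)^{4p}2^{k^*p}\le D$, so that sum is $O(D(k^*)^{1-2p})=O(D/\log^3D)$.

The first sum is
$$\int_0^D\frac{1+O(1/k(x))}{k(x)}\,dx+O(\log^2D).$$
The range $x\le D/\log^2D$ contributes $O(D/\log^2D)$. On the remaining range, $k(x)\ge(\log D)/p-O(\log\log D)$. Thus (8) is at most
$$\left(p+O\!\left(\frac{\log\log D}{\log D}\right)\right)\frac D{\log D}.$$
Since $D=\log n+O(\log\log n)$, Theorem 3 follows. ∎

## 6. The matching lower bound

**Theorem 11.** Suppose that either $p=2$ and $X$ is any normed space of dimension at least 2, or $2<p<\infty$ and $X=\ell_p$. Then every randomized online Steiner tree algorithm in $X$ has ratio at least
$$\left(p-O\!\left(\frac{\log\log\log n}{\log\log n}\right)\right)\frac{\log n}{\log\log n},$$
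where the implied constant depends only on $p$.

*Proof.* For a large integer $m$, put
$$w=\lceil\log m\rceil,\qquad\delta=\frac{1}{w\,m^{1/p}},\qquad K=2\lceil w^3/\delta\rceil,\qquad r_j=K^{-j}.$$

We choose a unit vector $u$, a norm-one linear functional $\varphi$ with $\varphi(u)=1$, and unit vectors $v_0,\dots,v_{m-1}\in\ker\varphi$. If $p=2$, use the Hahn–Banach theorem and take all $v_j$ equal. If $p>2$, take $u,v_0,\dots,v_{m-1}$ to be distinct standard basis vectors, and let $\varphi$ be the coordinate functional of $u$.

**A random curve.** A *$j$-cell* is an interval $[ir_j,(i+1)r_j]\subseteq[0,1]$ with $i$ an integer. We define continuous functions $f_j:\mathbb R\to\ker\varphi$ that vanish outside $[0,1]$ and are affine on every $j$-cell. Start with $f_0=0$. Call a $j$-cell *live* if $\|f_j'\|\le1/2$ on it. Choose $\xi_j$ uniformly in $[0,\delta]$, independently of all earlier choices, and put
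$$f_{j+1}(x)=\begin{cases}f_j(x)+\xi_j\operatorname{dist}(x,r_j\mathbb Z)\,v_j&\text{on live }j\text{-cells},\\ f_j(x)&\text{elsewhere.}\end{cases}$$
Since $K$ is even, $f_{j+1}$ is affine on $(j+1)$-cells. Every $f_j$ is 1-Lipschitz, because $1/2+\delta\le1$. Moreover, for every outcome and every $j\le m$,
$$\int_0^1\|f_j'\|\le1/w. \tag{9}$$

To see (9) when $p=2$, identify the slopes with scalars. A slope $a$ on a live cell becomes $a+\xi_j$ on one half and $a-\xi_j$ on the other. Each step thus increases $\int\|f_j'\|^2$ by at most $\delta^2$. The total is at most $m\delta^2=1/w^2$, and Cauchy–Schwarz gives (9). When $p>2$, we have $\|f_j'\|\le\delta m^{1/p}=1/w$ pointwise.

By (9), the live $j$-cells have total length at least $1-2/w$.

**The input.** Let $\gamma_j(x)=xu+f_j(x)$ and $T_j=\gamma_j(r_j\mathbb Z\cap[0,1])$. Then $T_j\subseteq T_{j+1}$. In stage $j=0,\dots,m-1$, present the new points of $T_j$ in order of increasing $x$. There are at most $K^m$ terminals. All lie on $\gamma_m([0,1])$, so (9) gives $L\le1+1/w$.

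Let $H_j$ be the algorithm's network after stage $j$. Define
$$g_j(z)=\|z-\gamma_j(\varphi(z))\|,\qquad U_j=\{z:g_j(z)\le wr_j\}.$$
The function $g_j$ is 3-Lipschitz, and $|g_{j+1}-g_j|\le\delta r_j/2$. Since $w/K+\delta/2\le1$,
$$U_{j+1}\subseteq\{z:g_j(z)\le r_j\}\subseteq U_j. \tag{10}$$
We claim that, for $0\le j<m$,
$$\mathbb E\,\big|H_j\cap(U_j\setminus U_{j+1})\big|\ge1-9/w. \tag{11}$$

**Proof of (11).** Condition on the algorithm's random choices and on $\xi_0,\dots,\xi_{j-1}$. This fixes $H_j$ and $U_j$, while $\xi_j$ remains uniform. Write $r=r_j$.

Along any segment, $g_j$ is piecewise convex, so $H_j\cap U_j$ is a finite union of segments and points. Associate each live cell with the terminal of $T_j$ over its left endpoint. Let $C$ be a component of $H_j\cap U_j$ that contains the terminals of exactly $q\ge1$ live cells. We show that
$$\mathbb E\,|C\setminus U_{j+1}|\ge(1-7/w)\,qr. \tag{12}$$

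First consider a live cell $I\subseteq\varphi(C)$. Fix a piecewise affine, possibly discontinuous, choice of points $z(x)\in C$ with $\varphi(z(x))=x$ for $x\in I$. Suppose $\tau=\operatorname{dist}(x,r\mathbb Z)\ge r/w$. The event $z(x)\in U_{j+1}$ says that
$$\|z(x)-\gamma_j(x)-\xi_j\tau v_j\|\le wr/K.$$
Any two values of $\xi_j$ satisfying this differ by at most $2wr/(K\tau)\le2w^2/K\le\delta/w$. So the event has probability at most $1/w$. The expected measure of $I\cap\varphi(C\setminus U_{j+1})$ is therefore at least $(1-2/w)(1-1/w)r\ge(1-3/w)r$.

As $\varphi$ is 1-Lipschitz, it follows that if $\varphi(C)$ contains $q'$ live cells, then
$$\mathbb E\,|C\setminus U_{j+1}|\ge(1-3/w)\,q'r. \tag{13}$$
If $C$ contains all of $T_j$, then $\varphi(C)\supseteq[0,1]$, and (13) gives (12).

Otherwise, the interval $\varphi(C)$ still contains all of the $q$ cells except possibly the rightmost, so (13) holds with $q'=q-1$. Also, $H_j$ connects $C$ to a terminal outside $C$, by a path that must leave $U_j$. Hence $g_j$ takes every value in $[0,wr]$ on $C$. By (10),
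$$|C\setminus U_{j+1}|\ge(w-1)r/3\ge wr/4. \tag{14}$$
Averaging (14) and (13) with weights $4/w$ and $1-4/w$ gives the lower bound $r+(1-7/w)(q-1)r$. This proves (12).

Summing (12) over the components gives at least $(1-7/w)(1-2/w)\ge1-9/w$, which proves (11).

**Conclusion.** By (10), the sets $U_j\setminus U_{j+1}$ are pairwise disjoint. The final network contains every $H_j$, so its expected length is at least $m(1-9/w)$. Since $L\le1+1/w$, some fixed input forces ratio at least $m(1-10/w)$.

Finally, $\log K\le(\log m)/p+4\log w+O(1)$. For large $n$, the choice
$$m=\left\lfloor\frac{\log n}{(\log\log n)/p+5\log\log\log n}\right\rfloor$$
therefore satisfies $K^m\le n$, and gives the stated bound. ∎

Theorems 3 and 11 with $p=2$ prove **Theorem 1**.

## 7. Other norms: proof of Theorem 2

We use three published facts.

- **(F1)** The norm of $\ell_p$, $1<p<\infty$, is $\max\{2,p\}$-convex. For $p\ge2$ this is Clarkson's inequality. For $p\le2$, inequality (1) holds with exponent 2 and $c=p-1$. See [4].
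- **(F2)** Every superreflexive space has an equivalent norm that is $p$-convex for some finite $p\ge2$ (Pisier [12]).
- **(F3)** Let $D_{0,q}$ be a single edge. Obtain $D_{j,q}$ from $D_{j-1,q}$ by replacing each edge with $q$ internally disjoint paths of two edges. For all $j\ge1$ and $q\ge2$, the shortest-path metric of $D_{j,q}$ embeds into every non-superreflexive Banach space with distortion at most 9 (Ostrovskii and Randrianantoanina [11, Theorem 1.3], who obtain $8+\varepsilon$).

**Superreflexive spaces.** Suppose $(X,\|\cdot\|)$ has an equivalent $p$-convex norm $\|\cdot\|_*$, scaled so that $\|\cdot\|_*\le\|\cdot\|$. For $\varepsilon>0$, put
$$\|x\|_\varepsilon=\big(\|x\|^p+\varepsilon\|x\|_*^p\big)^{1/p}.$$
This norm is within a factor $1+\varepsilon$ of $\|\cdot\|$. It is also $p$-convex: add the midpoint convexity inequality for $\|\cdot\|^p$ to $\varepsilon$ times inequality (1) for $\|\cdot\|_*$, and use the equivalence of the norms.

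Apply Theorem 3 to $\|\cdot\|_\varepsilon$. As $\varepsilon$ is arbitrary,
$$\limsup_{n\to\infty}R_X(n)\,\frac{\log\log n}{\log n}\le p.$$
In finite dimension we may take $\|\cdot\|_*$ Euclidean and $p=2$. Together with (F1), (F2) and Theorem 11, this proves (a), (b) and the first half of (c).

**Non-superreflexive spaces.** Lemma 5 does not use (1), so buying the base forest gives ratio $O(\log n)$ in every normed space. For the lower bound we adapt the diamond argument of [9] to allow arbitrary Steiner points in $X$.

Let $m\ge2$, and give the edges of $D_{j,m}$ length $2^{-j}$. The vertex set of each $D_{j,m}$, $j\le m$, is then isometrically contained in $D_{m,m}$. By (F3), embed $D_{m,m}$ in $X$ so that no distance grows and none shrinks by a factor of more than 9.

Start with the path $P_0=D_{0,m}$ and present its two endpoints. In stage $j=1,\dots,m$, replace each edge of $P_{j-1}$ by a uniformly random one of its $m$ two-edge paths. Call the result $P_j$, and present its $2^{j-1}$ new vertices. There are $2^m+1$ terminals in all, and $P_m$ shows that $L\le1$.

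Let $H_j$ be the network after stage $j$. Consider the open balls of radius $2^{-j}/18$ around the candidate new vertices of stage $j$. They are pairwise disjoint and do not contain the first terminal. So $H_j$ has total length at least $2^{j-1}\cdot2^{-j}/18=1/36$ in the chosen balls.

Given the past, each candidate is chosen with probability $1/m$. So the expected length of $H_{j-1}$ in the chosen balls is at most $\mathbb E|H_{j-1}|/m$. Thus
$$\mathbb E|H_j|-\mathbb E|H_{j-1}|\ge\frac1{36}-\frac{\mathbb E|H_m|}m.$$
Summing over $j$ gives $\mathbb E|H_m|\ge m/72$. Taking $m=\lfloor\log(n-1)\rfloor$ gives $R_X(n)=\Omega(\log n)$. ∎
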